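\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Shadow systems and sharp Lipschitz extension into finite dimensional spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lipschitz extension, H\"older extension, finite metric space, shadow system, uniform smoothness}
\subjclass[2020]{Primary: 46B85; Secondary: 54C20, 46B07, 52A21}

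\begin{abstract}
We study the extension of Lipschitz and H\"older maps with values in a finite dimensional space. We show that a Lipschitz map from a subset of $\ell_p$, $1\le p\le 2$, into $\ell_2^n$ extends to $\ell_p$ with a loss of $O(n^{1/p-1/2})$. This solves a problem posed by Johnson and Lindenstrauss in 1984. We also prove Kalton's conjecture on $\alpha$-H\"older maps from an arbitrary metric space into $\ell_2^n$, and we find that for $1/2<\alpha<1$ the optimal loss has order $n^{\alpha-1/2}/\log n$. Both upper bounds hold in a general form for uniformly smooth domains and uniformly convex targets. Finally, we close the gaps in the theorems of Johnson--Lindenstrauss and Marcus--Pisier on Hilbert-valued maps defined on $k$ points. The optimal losses have order $(\log k/\log\log k)^{1/2}$ and $(\log k/\log\log k)^{1/p-1/2}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a metric space, $Z$ a real Banach space and $0<\alpha\le1$. A map $f$ from a subset $S\subset X$ to $Z$ is $\alpha$-H\"older with constant $L$ if
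\[
\|f(s)-f(s')\|\le L\,d(s,s')^\alpha\qquad\text{for all } s,s'\in S.
\]
We denote by $e^\alpha(X,Z)$ the infimum of those $L$ such that every $\alpha$-H\"older map with constant $1$, defined on any subset of $X$, has an extension to $X$ with constant $L$. We write $e(X,Z)$ when $\alpha=1$, and $e_k(X,Z)$ when, in addition, only subsets with at most $k$ points are allowed. Equivalently, $e(X,Z)$ measures how well $Z$-valued operators on the Lipschitz-free spaces $\mathcal F(S)$ extend to $\mathcal F(X)$. Our aim is to find the order of these constants when $Z$ is finite dimensional or $S$ is finite. We refer to \cite{NR} for a survey.

In some cases neither the dimension nor the cardinality matters. Kirszbraun's theorem gives $e(\ell_2,\ell_2)=1$, and Minty \cite{Mi} proved that $e^{\alpha}(X,\ell_2)=1$ for every $X$ when $\alpha\le1/2$. More generally, $e^\alpha(X,Z)$ is finite if $X$ is $p$-uniformly smooth, $Z$ is $q$-uniformly convex and $\alpha\le p/q$ \cite{Ba,Na,NPSS}. Outside this range extension may fail. For $k$-point subsets, Johnson and Lindenstrauss \cite{JL} proved that $e_k(X,\ell_2)\le C\sqrt{\log k}$ for every $X$. Marcus and Pisier \cite{MP} proved that $e_k(\ell_p,\ell_2)\le C_p(\log k)^{1/p-1/2}$ for $1<p<2$. The lower bounds in \cite{JL} have $\log k/\log\log k$ in place of $\log k$.

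For the target $\ell_2^n$ and an arbitrary subset, extending each coordinate separately costs $\sqrt n$. The next two problems ask for better exponents.

\begin{problem}[{Johnson--Lindenstrauss \cite[Problem 1]{JL}}]\label{pr:JL}
Is $e(\ell_p,\ell_2^n)\le C_p\,n^{1/p-1/2}$ for $1<p<2$?
\end{problem}

\begin{problem}[{Kalton \cite[Problem 11.3]{Kal}}]\label{pr:K}
Is $e^\alpha(\ell_\infty,\ell_2^n)\le C\,n^{\alpha-1/2}$ for $1/2\le\alpha\le1$?
\end{problem}

Naor and Rabani \cite{NR} placed both problems in a conjectural nonlinear version of a theorem of K\"onig, Retherford and Tomczak-Jaegermann \cite{KRT}. They also proved that $e^\alpha(\ell_\infty,\ell_2^n)\ge c\,(n^{(2\alpha-1)/(4\alpha)}+n^{\alpha^2-1/2})$, and asked whether the bound in Problem~\ref{pr:K} would be sharp. To our knowledge, none of these estimates has been improved since.

In Section~\ref{sec:shadow}, our construction resembles one in the work of Alexander, Fradelizi, Garc\'ia-Lirola and Zvavitch \cite{AFGZ} on the volume product of Lipschitz-free spaces. They encode a finite metric space by a polytope, so that changing a distance slides vertices in a fixed direction, and they exploit convexity along this \emph{shadow system} \cite{RS}. We encode the distances from a point $x$ to $S$ as heights of points placed over $f(S)$. Moving $x$ slides these points vertically. The support function of their convex hull is then nearly convex in $x$ and the dual variable together. A weighted form of the insertion lemma of Ilmanen and Kry\v stof \cite{Il,Kr} replaces it by a smooth function on $X\times Z^*$.

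In Section~\ref{sec:scale}, we average the partial gradient of this function over the unit ball of $Z^*$. This approximates $f$ at one scale, and it is the only step in which the dimension appears. Obtaining an extension as a partial gradient of a scalar function on a product space is an idea of Azagra, Le Gruyer and Mudarra \cite{ALM}, who worked in Hilbert spaces. Smoothing by averages over balls, and combining scales as we do afterwards, are in the spirit of \cite{JLS,LN}.

In Section~\ref{sec:upper}, we prove that
\[
e^\alpha(X,Z)\le C_{X,Z}\,n^{\alpha/p-1/q},\qquad p/q\le\alpha\le1,
\]
for $p$-uniformly smooth $X$ and $n$-dimensional $q$-uniformly convex $Z$. The constant depends only on the smoothness and convexity constants. This answers Problems~\ref{pr:JL} and~\ref{pr:K} positively. For $p/q<\alpha<1$ we gain a further factor of $\log n$. We also improve the upper bounds of \cite{JL} and \cite{MP} so that they meet the known lower bounds.

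Finally, in Section~\ref{sec:lower}, we use a weighted grid to show that our estimates for Euclidean targets have the right order. In particular, the exponent in Problem~\ref{pr:K} is optimal, but the bound itself is too large by a factor of order $\log n$ for each $1/2<\alpha<1$.

Throughout, $c$ and $C$ are positive absolute constants which may change from line to line. Any dependence on parameters is shown by subscripts. Balls $B(s,R)$ are closed, and $|\cdot|$ denotes the Euclidean norm, volume or cardinality, according to the context.

\section{Relationship to shadow systems}\label{sec:shadow}

Let $1\le p\le2$ and $\sigma\ge1$. A Banach space $X$ is \emph{$(p,\sigma)$-smooth} if
\begin{equation}\label{eq:smooth}
\|x+h\|^p+\|x-h\|^p\le2\|x\|^p+2(\sigma\|h\|)^p\qquad\text{for all }x,h\in X.
\end{equation}
Every Banach space is $(1,1)$-smooth. The space $L_p$ is $(p,1)$-smooth for $1\le p\le2$ and $(2,\sqrt{p-1})$-smooth for $2\le p<\infty$, see \cite{BCL}. Let $2\le q<\infty$ and $r=q/(q-1)$. We say that $Z$ is \emph{$(q,\kappa)$-convex} if $Z^*$ is $(r,\kappa)$-smooth. By \cite{BCL}, this is the usual $q$-uniform convexity with constant $\kappa$.

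In this section and the next we fix such spaces $X$ and $Z$, with $\dim Z=n$, and we put
\[
Y=Z^*,\qquad \beta=\frac1p-\frac1q=\frac1p+\frac1r-1\ge0 .
\]
A vector $\eta=(h,g)\in X\times Y$ is \emph{short} if $\sigma\|h\|\le1$ and $\kappa\|g\|\le1$. We write
\[
\omega(\eta)=(\sigma\|h\|)^p+(\kappa\|g\|)^r .
\]
To a short $\eta$ and $t\in[0,1]$ we associate an \emph{average} $T$, acting on functions on $X\times Y$, and its size $|T|$:
\[
Tu(\xi)=t\,u(\xi+(1-t)\eta)+(1-t)\,u(\xi-t\eta),\qquad |T|=t(1-t)\,\omega(\eta).
\]
Averages are linear and order preserving. They fix affine functions and commute with each other. Finally, let
\[
\Phi(x,y)=1+\|x\|^8+\|y\|^8 .
\]

Our data will be a finite nonempty set $S\subset X$, numbers $b_s\ge1$ and a map $f\colon S\to Z$ such that
\begin{equation}\label{eq:data}
\|f(s)-f(s')\|\le(b_s+b_{s'})\bigl(1+\|s-s'\|^2\bigr)\qquad\text{for all }s,s'\in S.
\end{equation}
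A H\"older map with constant $1$ satisfies \eqref{eq:data} with $b_s=1$. General weights are needed only in Section~\ref{sub:finite}.

\begin{proposition}\label{prop:u}
Assume \eqref{eq:data}. There is a function $u\colon X\times Y\to\RR$ such that, for every $s\in S$, every average $T$ and every $(x,y)\in X\times Y$,
\begin{align*}
|u(x,y)-\langle y,f(s)\rangle|&\le Cb_s^2\,\Phi(x-s,y),\\
|Tu(x,y)-u(x,y)|&\le C|T|\,b_s^2\,\Phi(x-s,y).
\end{align*}
\end{proposition}

To explain the construction, consider the polytopes
\[
P_x=\conv\bigl\{\bigl(f(s),-A(b_s^2+\|x-s\|^8)\bigr):s\in S\bigr\}\subset Z\times\RR ,
\]
where $A$ is a large constant. If the heights were affine in $x$, then $P_x$ would be a shadow system along each line. Its support function at $(y,1)$ would then be a convex function of $(x,y)$, being a maximum of affine functions. The first lemma controls how far the heights are from affine.

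\begin{lemma}\label{lem:Phi}
There is an absolute constant $C_0\ge1$ such that $T\Phi\le(1+C_0|T|)\Phi$ for every average $T$.
\end{lemma}

\begin{proof}
Let $\eps=(\sigma\|h\|)^p\le1$ and write $\|x\pm h\|=a\pm a'$. Then $a'^2\le\|h\|^2\le\eps$. By convexity and \eqref{eq:smooth}, $a^p\le\|x\|^p+\eps$, so that $a\le\|x\|+1$ and $a^8\le\|x\|^8+8\eps(1+\|x\|)^8$. Therefore
\[
\tfrac12\bigl(\|x+h\|^8+\|x-h\|^8\bigr)\le a^8+C(1+a)^6a'^2\le\|x\|^8+C\eps(1+\|x\|^8).
\]
The same computation holds in $Y$. Hence, for every short $\eta$,
\[
\Phi(\xi+\eta)+\Phi(\xi-\eta)-2\Phi(\xi)\le C\omega(\eta)\Phi(\xi).
\]
Let $\phi(\lambda)$ be the convex function $\Phi(\xi+\lambda\eta)$ minus a supporting affine function at $\lambda=0$. Then $\phi\ge0$, and for $|\lambda|\le1$ we get $\phi(\lambda)\le C\omega(\lambda\eta)\Phi(\xi)\le C|\lambda|\omega(\eta)\Phi(\xi)$. Thus
\[
T\Phi(\xi)-\Phi(\xi)=t\phi(1-t)+(1-t)\phi(-t)\le2C|T|\Phi(\xi).\qedhere
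\]
\end{proof}

The second lemma inserts a smooth function between a nearly convex and a nearly concave one. For constant $W$, this is essentially Kry\v stof's version \cite{Kr} of Ilmanen's lemma. We need a weight because $\langle y,f(s)\rangle$ is bilinear in $y$ and $f(s)$, so it grows too fast for a uniform bound.

\begin{lemma}\label{lem:insert}
Let $u_-,u_+$ and $W>0$ be functions on $X\times Y$ with $u_-\le u_+\le u_-+W$. Assume that, for every average $T$,
\[
Tu_-\ge u_--|T|W,\qquad Tu_+\le u_++|T|W,\qquad TW\le(1+C_0|T|)W.
\]
Then there is $u$ with $u_-\le u\le u_+$ and $|Tu-u|\le4C_0|T|W$ for every average $T$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of functions $v\le u_+$ such that $Uv\ge v-2|U|W$ for every average $U$. It contains $u_-$. Let $u$ be the pointwise supremum of $\mathcal C$. Since averages preserve order, $u\in\mathcal C$. It remains to bound $Tu-u$ from above.

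Fix $T$, and put $w=Tu-|T|W$ and $\eps=3C_0|T|$. Then $w\le Tu_+-|T|W\le u_+$. Since $U$ and $T$ commute,
\[
Uw-w=T(Uu-u)-|T|(UW-W)\ge-2|U|\,TW-C_0|T||U|W\ge-(2+\eps)|U|W .
\]
Consequently $v=(w+\eps u_-)/(1+\eps)$ satisfies $v\le u_+$ and $Uv-v\ge-2|U|W$. So $v\in\mathcal C$, whence $v\le u$. This gives
\[
Tu-u\le|T|W+\eps(u-u_-)\le(1+3C_0)|T|W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:u}]
Let $N_s(x,y)=A(b_s^2+\Phi(x-s,y))$ and $N=\min_sN_s$. By \eqref{eq:data},
\[
|\langle y,f(s)-f(s')\rangle|\le(b_s+b_{s'})\,\|y\|\,\bigl(1+2\|x-s\|^2+2\|x-s'\|^2\bigr).
\]
Using the inequality $a_1a_2a_3\le a_1^2+a_2^4+a_3^4$, we can choose an absolute constant $A$ so that
\begin{equation}\label{eq:compat}
|\langle y,f(s)-f(s')\rangle|\le\tfrac12\bigl(N_s(x,y)+N_{s'}(x,y)\bigr).
\end{equation}
Define
\[
u_-=\max_{s\in S}\bigl(\langle y,f(s)\rangle-N_s\bigr),\qquad u_+=\min_{s\in S}\bigl(\langle y,f(s)\rangle+N_s\bigr).
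\]
Up to a function of $y$, $u_-$ is the support function of $P_x$ at $(y,1)$. By \eqref{eq:compat} we have $u_-\le u_+$, and clearly $u_+\le u_-+2N$.

Lemma~\ref{lem:Phi} gives $TN_s\le(1+C_0|T|)N_s$, and hence $TN\le(1+C_0|T|)N$. Suppose that $s$ attains the maximum defining $u_-(\xi)$ and that $s'$ attains the minimum defining $N(\xi)$. By \eqref{eq:compat}, $N_s-N_{s'}\le\frac12(N_s+N_{s'})$ at $\xi$, that is, $N_s(\xi)\le3N(\xi)$. Since $\langle y,f(s)\rangle$ is affine,
\[
Tu_-(\xi)\ge\langle y,f(s)\rangle-TN_s(\xi)\ge u_-(\xi)-3C_0|T|N(\xi).
\]
In the same way, $Tu_+\le u_++3C_0|T|N$. So Lemma~\ref{lem:insert} applies with $W=3C_0N$. For every $s\in S$, the resulting function satisfies $|u-\langle y,f(s)\rangle|\le N_s$ and $|Tu-u|\le C|T|N_s$. Finally, $N_s\le2Ab_s^2\Phi(x-s,y)$.
\end{proof}

\section{Approximation at a single scale}\label{sec:scale}

We now turn $u$ into a $Z$-valued map. It has two moduli of continuity at once: a H\"older one which does not depend on the dimension, and a Lipschitz one which does.

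\begin{theorem}\label{th:scale}
Assume \eqref{eq:data}. There is a map $F\colon X\to Z$ such that, for all $s\in S$ and $x,x'\in B(s,8)$,
\begin{align}
\|F(x)-f(s)\|&\le C\kappa b_s^2,\label{eq:near}\\
\|F(x)-F(x')\|&\le C\kappa b_s^2\min\{\tau^{p/q},\,n^\beta\tau\},\qquad\text{where }\tau=\sigma\|x-x'\|.\label{eq:mod}
\end{align}
\end{theorem}

The dimension enters through the following estimate for the average length of chords.

\begin{lemma}\label{lem:chord}
Let $g\in Y$ be a unit vector and $\ell_0=(4n)^{-1/r}/\kappa$. Let $P$ be the image of $B_Y$ in $Y/\RR g$, and let $\ell(z)$ be the length of the chord of $B_Y$ over $z\in P$. Then $\int_P\ell_0\,dz\le\int_P\ell(z)\,dz$.
\end{lemma}

\begin{proof}
Let $z\in(1-\frac1{2n})P$ and let $y$ have least norm on the line over $z$. Then $\|y\|^r\le1-\frac1{2n}$ and $\|y\pm\ell_0g\|\ge\|y\|$. The smoothness of $Y$ therefore gives
\[
\|y\pm\ell_0g\|^r\le\|y\|^r+2(\kappa\ell_0)^r\le1 .
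\]
So $\ell\ge2\ell_0$ on a subset of $P$ of relative measure $(1-\frac1{2n})^{n-1}\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:scale}]
Let $u$ be given by Proposition~\ref{prop:u}. Fix $s\in S$, and write $b=b_s^2$ and $\Omega=B(s,9)\times2B_Y$. On $\Omega$ we have $|u-\langle y,f(s)\rangle|\le Cb$. If $\eta$ is short and $\xi,\xi+\eta\in\Omega$, then evaluating $Tu-u$ at $\xi+t\eta$ gives
\begin{equation}\label{eq:line}
\bigl|u(\xi+t\eta)-u(\xi)-t\bigl(u(\xi+\eta)-u(\xi)\bigr)\bigr|\le Cb\,t\,\omega(\eta),\qquad 0\le t\le1 .
\end{equation}

The same estimates hold on any bounded set, with a constant depending on the set. They imply that $u(x,\cdot)$ is locally Lipschitz. They also imply that, for a unit vector $g$, any two of the quotients $(u(x,y+\lambda g)-u(x,y))/\lambda$ with $0<|\lambda|\le\eps$ differ by $O(\eps^{r-1})$, locally uniformly in $y$. Since $r>1$, it follows that $u(x,\cdot)$ is continuously differentiable. Its gradient takes values in $Y^*=Z$, and we define
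\[
F(x)=\frac1{|B_Y|}\int_{B_Y}\nabla_yu(x,y)\,dy .
\]

Let $x\in B(s,8)$, $y\in B_Y$ and $\kappa\|g\|=1$. Take $\eta=(0,g)$ in \eqref{eq:line}, divide by $t$ and let $t\to0$. We get $|\langle g,\nabla_yu(x,y)-f(s)\rangle|\le Cb$. This proves \eqref{eq:near}, and hence also \eqref{eq:mod} when $\tau\ge1$.

Assume now that $0<\tau<1$, and put $D(y)=u(x',y)-u(x,y)$.

\begin{claim}
If $y\in B_Y$ and $0<\eps=\kappa\|g\|\le1$, then
\begin{equation}\label{eq:mixed}
|D(y+g)-D(y)|\le Cb\,\tau\eps\,\max\{\tau^p,\eps^r\}^{-\beta}.
\end{equation}
\end{claim}

For any short vector $(h,g)$, put
\[
\square(h,g)=u(x+h,y+g)-u(x+h,y)-u(x,y+g)+u(x,y).
\]
The four points form a parallelogram in $\Omega$. Applying \eqref{eq:line} with $t=1/2$ to its two diagonals gives $|\square(h,g)|\le Cb\,\omega(h,g)$. Applying \eqref{eq:line} to two opposite sides then gives
\[
|\square(th,g)|+|\square(h,tg)|\le Cb\,t\,\omega(h,g),\qquad0\le t\le1 .
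\]
Let $\delta=\max\{\tau^p,\eps^r\}\le1$. Lengthen one of the vectors $x'-x$ and $g$ until both terms of $\omega$ equal $\delta$. The new pair is short, and the original one is recovered with $t=\tau\eps\,\delta^{-1/p-1/r}$. Hence $|\square(x'-x,g)|\le Cb\,t\delta=Cb\,\tau\eps\,\delta^{-\beta}$, which is the claim.

Letting $\eps\to0$ in \eqref{eq:mixed}, we obtain $\|\nabla D\|\le C\kappa b\,\tau^{1-p\beta}=C\kappa b\,\tau^{p/q}$ on $B_Y$. This is the first bound in \eqref{eq:mod}.

For the second one, fix a unit vector $g$ and use the notation of Lemma~\ref{lem:chord}. We have $1-r\beta=r(1-1/p)\ge0$. So, by \eqref{eq:mixed}, the increment of $D$ along a segment of $B_Y$ of length at most $\ell_0$ is at most
\[
Cb\,\tau(\kappa\ell_0)^{1-r\beta}\le C\kappa b\,\tau n^\beta\ell_0 .
\]
Along a chord of length $\ell$, it is therefore at most $C\kappa b\,\tau n^\beta(\ell+\ell_0)$. Normalize the measure on $P$ so that $\int_P\ell=|B_Y|$. By Fubini's theorem and Lemma~\ref{lem:chord},
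\[
|\langle g,F(x')-F(x)\rangle|=\frac1{|B_Y|}\Bigl|\int_{B_Y}\partial_gD\Bigr|\le\frac{C\kappa b\,\tau n^\beta}{|B_Y|}\int_P(\ell+\ell_0)\le2C\kappa b\,\tau n^\beta .
\]
Taking the supremum over $g$ finishes the proof.
\end{proof}

\section{Upper bounds for the extension constants}\label{sec:upper}

Approximations at all scales can be joined into an extension. The argument is the standard one, see e.g.\ \cite{JLS,LN}.

\begin{lemma}\label{lem:glue}
Let $X$ and $Z$ be Banach spaces, $S\subset X$ a finite nonempty set, $f\colon S\to Z$ an $\alpha$-H\"older map with constant $1$, and $L\ge1$. Assume that for each $j\in\ZZ$ there is $G_j\colon X\to Z$ such that
\[
\|G_j(x)-f(s)\|\le L2^{j\alpha}\qquad\text{and}\qquad\|G_j(x)-G_j(x')\|\le L\|x-x'\|^\alpha
\]
whenever $s\in S$ and $x,x'\in B(s,6\cdot2^j)$. Then $f$ has an extension to $X$ which is $\alpha$-H\"older with constant $CL$.
\end{lemma}

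\begin{proof}
Let $\delta(x)$ be the distance from $x$ to $S$, and let $s_x\in S$ be a nearest point. Let $\chi_j$ be the function on $(0,\infty)$ which is affine between consecutive powers of $2$, equals $1$ at $2^j$ and vanishes at the other powers. Put $F=f$ on $S$ and
\[
F(x)=\sum_j\chi_j(\delta(x))\,G_j(x),\qquad x\notin S.
\]
Then $\|F(x)-f(s_x)\|\le2L\delta(x)^\alpha$ for all $x$. Take $x,x'$ with $\delta(x')\le\delta(x)$.

\emph{Case 1. $\|x-x'\|\ge\delta(x)/2$.} Then $\|s_x-s_{x'}\|\le5\|x-x'\|$, and so $\|F(x)-F(x')\|\le(8L+5)\|x-x'\|^\alpha$.

\emph{Case 2. $\|x-x'\|<\delta(x)/2$.} Only the indices with $\delta(x)/4<2^j<2\delta(x)$ occur in $F(x)$ and $F(x')$. There are at most three, and for each of them $x,x'\in B(s_x,6\cdot2^j)$. We write $F(x)-F(x')$ as
\[
\sum_j\chi_j(\delta(x))\bigl(G_j(x)-G_j(x')\bigr)+\sum_j\bigl(\chi_j(\delta(x))-\chi_j(\delta(x'))\bigr)\bigl(G_j(x')-f(s_x)\bigr).
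\]
The first sum has norm at most $L\|x-x'\|^\alpha$. The second has norm at most $CL\delta(x)^{\alpha-1}\|x-x'\|\le CL\|x-x'\|^\alpha$.
\end{proof}

\subsection{Finite dimensional targets}

We can now prove our main result.

\begin{theorem}\label{th:main}
Let $X$ be $(p,\sigma)$-smooth and let $Z$ be $(q,\kappa)$-convex of dimension $n$.
\begin{itemize}
\item[a)] If $p/q\le\alpha\le1$, then $e^\alpha(X,Z)\le C\sigma^\alpha\kappa\,n^{\alpha/p-1/q}$.
\item[b)] If $p/q<\alpha<1$ and $n\ge2$, then $e^\alpha(X,Z)\le C_{\alpha,p,q}\,\sigma^\alpha\kappa\,n^{\alpha/p-1/q}/\log n$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $f\colon S\to Z$ be $\alpha$-H\"older with constant $1$. We may assume that $S$ is finite. Indeed, $Z$ is finite dimensional, so extensions from the finite subsets of $S$ with a common constant have a pointwise cluster point.

For $\rho>0$, apply Theorem~\ref{th:scale} with $b_s=1$ to the map $s\mapsto\rho^{-\alpha}f(\rho s)$ on $\rho^{-1}S$, and scale back. Write
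\[
K=n^{\alpha/p-1/q}\ge1,\qquad\theta=n^{1/p}\sigma\|x-x'\|/\rho .
\]
We obtain $F_\rho\colon X\to Z$ such that, for $s\in S$ and distinct $x,x'\in B(s,8\rho)$,
\begin{align*}
\|F_\rho(x)-f(s)\|&\le C\kappa\rho^\alpha,\\
\|F_\rho(x)-F_\rho(x')\|&\le C\sigma^\alpha\kappa K\,\|x-x'\|^\alpha\min\{\theta^{p/q-\alpha},\theta^{1-\alpha}\}.
\end{align*}
The minimum is at most $1$. So a) follows from Lemma~\ref{lem:glue} with $G_j=F_{2^j}$.

In case b), the sum of the minima over all $\rho\in\{2^i:i\in\ZZ\}$ is at most $C_{\alpha,p,q}$, since it is dominated by two geometric series. Let $m=1+\lfloor\frac12\log_2K\rfloor$ and
\[
G_j=\frac1m\sum_{i=j}^{j+m-1}F_{2^i}.
\]
These maps satisfy the hypotheses of Lemma~\ref{lem:glue} with $L=C\kappa\sqrt K+C_{\alpha,p,q}\,\sigma^\alpha\kappa K/m$. It remains to note that $\sqrt K\le CK/m$ and $m\ge\frac12(\alpha/p-1/q)\log_2n$.
\end{proof}

Every metric space is isometric to a subset of a Banach space, and the latter is $(1,1)$-smooth. So we get the following solution of Problems~\ref{pr:JL} and~\ref{pr:K}.

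\begin{corollary}\label{cor:problems}
For $1\le p\le2$ we have $e(\ell_p,\ell_2^n)\le Cn^{1/p-1/2}$. For every metric space $X$ and $1/2\le\alpha\le1$ we have $e^\alpha(X,\ell_2^n)\le Cn^{\alpha-1/2}$.
\end{corollary}

\begin{remark}
Theorem~\ref{th:main} also gives the estimates for $e^\alpha(\ell_p,\ell_q^n)$ and $e^\alpha(\ell_\infty,\ell_q^n)$, $1<p,q<\infty$, predicted in \cite[Section 1.2]{NR}. The general conjecture there assumes only Markov type of $X$ and metric Markov cotype of $Z$. Our proof uses the linear structure of $X$ and the uniform convexity of $Z$, and it does not decide that conjecture.
\end{remark}

\subsection{Finite subsets}\label{sub:finite}

Corollary~\ref{cor:problems}, combined with dimension reduction as in \cite{JL}, gives back the theorem of Marcus and Pisier. To do better, we reduce the dimension separately at each scale. We then use the fact that a $k$-point set cannot grow fast at many scales around the same point. This observation comes from \cite{FHRT}, and it was first used for Lipschitz extension in \cite{LN}.

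\begin{theorem}\label{th:finite}
Let $X$ be $(p,\sigma)$-smooth with $1\le p<2$, and let $k\ge16$. Then
\[
e_k(X,\ell_2)\le C_p\,\sigma\Bigl(\frac{\log k}{\log\log k}\Bigr)^{1/p-1/2}.
\]
In particular, $e_k(X,\ell_2)\le C\sqrt{\log k/\log\log k}$ for every metric space $X$.
\end{theorem}

Fix $S\subset X$ with $1\le|S|\le k$ and a $1$-Lipschitz map $f\colon S\to\ell_2$. We may assume that $f$ takes values in $\ell_2^k$. Put $\beta=1/p-1/2$ and $v(s,R)=|S\cap B(s,R)|$.

\begin{lemma}\label{lem:local}
For every integer $n\ge1$ and every $\rho>0$ there is $F_\rho\colon X\to\ell_2^k$ such that, for $s\in S$ and $x,x'\in B(s,6\rho)$,
\[
|F_\rho(x)-f(s)|\le C\gamma(s,\rho)\rho,\qquad|F_\rho(x)-F_\rho(x')|\le C\gamma(s,\rho)\,\sigma n^\beta\|x-x'\|,
\]
where
\[
\gamma(s,\rho)=1+\frac1n\sum_{i\ge1}2^{-i}\log\frac{v(s,2^{i+2}\rho)}{v(s,\rho)} .
\]
\end{lemma}

\begin{proof}
By scaling, assume that $\rho=1$. Go through the points of $S$ in non-increasing order of $v(\cdot,1)$. Keep a point if it is at distance greater than $2$ from all points already kept. Let $S'$ be the set of kept points.

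Let $\Pi$ be an $n\times k$ matrix with independent entries, uniform in $\{\pm n^{-1/2}\}$. Then $\EE\,\Pi^*\Pi=I$. For every random vector $z\in\ell_2^n$ and unit vector $w$, we have $\EE\langle\Pi w,z\rangle\le(\EE|z|^2)^{1/2}$. Thus
\begin{equation}\label{eq:adjoint}
|\EE\,\Pi^*z|\le(\EE|z|^2)^{1/2}.
\end{equation}
If $|w|\le1$, each coordinate $\zeta$ of $\sqrt n\,\Pi w$ satisfies $\EE e^{\lambda\zeta}\le e^{\lambda^2/2}$, and hence $\EE e^{\zeta^2/4}\le\sqrt2$. So $\mathbb P(|\Pi w|^2>a)\le2^{n/2}e^{-na/4}$. By the union bound, for any finite nonempty subset $E$ of the unit ball,
\begin{equation}\label{eq:max}
\Bigl\|\max_{w\in E}|\Pi w|^2\Bigr\|_{L_2}\le C\Bigl(1+\frac{\log|E|}n\Bigr).
\end{equation}

For $s'\in S'$ define
\[
b_{s'}=1+\max\Bigl\{\frac{|\Pi(f(s')-f(s''))|}{\|s'-s''\|^2}:s''\text{ was kept before }s'\Bigr\},
\]
with $\max\emptyset=0$. Then $\Pi f\colon S'\to\ell_2^n$ satisfies \eqref{eq:data}. Let $F_\Pi$ be given by Theorem~\ref{th:scale}, and put $F_1=\EE\,\Pi^*F_\Pi$. This is a finite average.

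Given $s\in S$, there is $s'\in S'$ with $\|s-s'\|\le2$ and $v(s',1)\ge v(s,1)$. For $i\ge1$, consider the points $s''$ kept before $s'$ with $2^i<\|s'-s''\|\le2^{i+1}$. The balls $B(s'',1)$ are disjoint, lie in $B(s,2^{i+2})$, and each contains at least $v(s,1)$ points of $S$. So there are at most $v(s,2^{i+2})/v(s,1)$ such points.

Let $M_i$ be the maximum of $|\Pi(f(s')-f(s''))|/\|s'-s''\|$ over these points. Then $b_{s'}\le1+\sum_i2^{-i}M_i$, and so $b_{s'}^2\le2+2\sum_i2^{-i}M_i^2$. By \eqref{eq:max},
\[
\|b_{s'}^2\|_{L_2}\le C\gamma(s,1).
\]
Now $B(s,6)\subset B(s',8)$, $|f(s)-f(s')|\le2$ and
\[
F_1(x)-f(s')=\EE\,\Pi^*\bigl(F_\Pi(x)-\Pi f(s')\bigr).
\]
Both estimates follow from \eqref{eq:near}, \eqref{eq:mod} and \eqref{eq:adjoint}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
Let $m=\lceil\frac\beta2\log_2\log k\rceil$ and $n=\lceil(\log k)/m\rceil$. Since $1\le v\le k$, telescoping gives
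\[
\sum_{l\in\ZZ}\log\frac{v(s,2^{i+2+l})}{v(s,2^l)}\le(i+2)\log k .
\]
Hence, for all $s\in S$ and $j\in\ZZ$,
\[
\frac1m\sum_{l=j}^{j+m-1}\gamma(s,2^l)\le1+\frac{4\log k}{mn}\le5 .
\]
By Lemma~\ref{lem:local}, the maps $G_j=\frac1m\sum_{l=j}^{j+m-1}F_{2^l}$ satisfy the hypotheses of Lemma~\ref{lem:glue} with $\alpha=1$ and $L=C(2^m+\sigma n^\beta)$. Since $2^m\le2(\log k)^{\beta/2}$ and $n\le C_p\log k/\log\log k$, the result follows.
\end{proof}

\section{Optimality}\label{sec:lower}

We finish by showing that the bounds for Euclidean targets cannot be improved. Part b) below is due to Johnson and Lindenstrauss \cite{JL}, and it comes out of the same proof. As in \cite{JL,NR}, we start from a net in a Euclidean subspace. The new ingredient is a grid whose edges have many different lengths.

\begin{theorem}\label{th:lower}
Let $1\le p<2$, $n\ge2$ and $k\ge16$.
\begin{itemize}
\item[a)] If $p/2<\alpha<1$, then $e^\alpha(\ell_p,\ell_2^n)\ge c\,n^{\alpha/p-1/2}/\log n$.
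\item[b)] $e(\ell_p,\ell_2^n)\ge c\,n^{1/p-1/2}$ and $e_k(\ell_p,\ell_2)\ge c\,(\log k/\log\log k)^{1/p-1/2}$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $p/2<\alpha\le1$, and put $d=2n$, $P=p/\alpha\in[1,2)$ and $K=d^{1/P-1/2}$. By Kashin's theorem \cite{Kas}, there is an $n$-dimensional subspace $E\subset\RR^d$ on which $\|v\|_1\ge c_0\sqrt d\,|v|$, where $c_0>0$ is absolute. By H\"older's inequality, $\|v\|_P\ge c_0K|v|$ on $E$. Set
\[
\delta=2\sqrt d/c_0,\qquad R=2\delta+4(\sqrt d\,\delta+d).
\]
Let $B$ be the Euclidean ball of radius $R$ in $E$, and let $\mathcal N$ be a maximal $\delta$-separated subset of $B$. Then $|\mathcal N|\le(1+2R/\delta)^n\le e^{Cn\log n}$.

Let $M$ be the least power of $2$ with $M\ge2R+1$. For $a\in\ZZ$, put $w(a)=\gcd(a,M)$ if $\alpha<1$, and $w(a)=1$ if $\alpha=1$. The function $w$ is $M$-periodic. Its mean $\overline w$ equals $1+\frac12\log_2M\le C\log n$ in the first case and $1$ in the second. Define $\psi\colon\ZZ\to\RR$ by
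\[
\psi(0)=0,\qquad\psi(a)-\psi(a-1)=w(a)^{1/\alpha}.
\]
Among any $l\le M$ consecutive integers there is a multiple of the largest power of $2$ not exceeding $l$. So in both cases $|\psi(a)-\psi(a')|^\alpha\ge|a-a'|/2$ whenever $|a-a'|\le M$. Let $\Psi\colon\ZZ^d\to\ell_p^d$ apply $\psi$ to each coordinate. Then
\begin{equation}\label{eq:grid}
\|\Psi(a)-\Psi(a')\|_p^\alpha\ge\tfrac12\|a-a'\|_P\qquad\text{if }\|a-a'\|_\infty\le M .
\end{equation}

For $z\in[0,M)^d$ and distinct $t,t'\in\mathcal N$ we have
\[
\|\lfloor z+t\rfloor-\lfloor z+t'\rfloor\|_P\ge c_0K|t-t'|-d^{1/P}\ge\tfrac12c_0K|t-t'| ,
\]
where integer parts are taken coordinatewise. By \eqref{eq:grid}, the formula $f_z(\Psi(\lfloor z+t\rfloor))=t$, $t\in\mathcal N$, defines an $\alpha$-H\"older map into $E$ with constant $4/(c_0K)$.

\begin{claim}
If every $f_z$ has an extension $F_z\colon\ell_p^d\to E$ with constant $L$, then $L\overline w\ge1/4$.
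\end{claim}

We may assume that $L\overline w\le1$. Fix $z$ with no integer coordinate, and let $G=F_z\circ\Psi$. Along the edges of the grid we have $|G(a)-G(a-e_i)|\le Lw(a_i)$. Extend $G$ to a Lipschitz map $\RR^d\to E$ which is affine in each variable on each unit cube. Off the faces of these cubes,
\[
|\partial_iG(x)|\le Lw(\lceil x_i\rceil).
\]

For $v\in B$, let $t=t(v)\in\mathcal N$ be a nearest point, chosen measurably. Then $|v-t|\le\delta$ and $G(\lfloor z+t\rfloor)=t$. Changing one coordinate at a time, we get
\[
|G(z+v)-v|\le\delta+L\Delta(z,v),\qquad\Delta(z,v)=\sum_{i=1}^d\int_{|\lambda|\le|v_i-t_i|+1}w(\lceil z_i+v_i+\lambda\rceil)\,d\lambda .
\]
The mean of $\Delta(z,v)$ over $z\in[0,M)^d$ is at most $2\overline w(\sqrt d\,\delta+d)$.

Consider $v\mapsto G(z+v)$ as a vector field on $E$. For almost every $v\in E$, the point $z+v$ lies off the faces of the cubes. Since $G$ takes values in $E$, the divergence of the field at such a point is the trace of $DG(z+v)$, which is at most $L\sum_iw(\lceil z_i+v_i\rceil)$. The divergence theorem on $B$ yields
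\[
L\,\avg_{v\in B}\sum_{i=1}^dw(\lceil z_i+v_i\rceil)\ge\frac n{R^2}\,\avg_{v\in\partial B}\langle G(z+v),v\rangle\ge n\Bigl(1-\frac{\delta+L\,\avg_{v\in\partial B}\Delta(z,v)}R\Bigr).
\]
The outer terms do not involve $G$, and we average them over $z$. By the choice of $R$, we obtain $Ld\,\overline w\ge n/2$. This proves the claim.

It follows that $e^\alpha(\ell_p,\ell_2^n)\ge c_0K/(16\overline w)$. This is a) and the first part of b). For the second part, take the largest $n$ with $e^{Cn\log n}\le k$. Each $f_z$ is defined on at most $k$ points, and an extension with values in $\ell_2$ can be projected orthogonally onto $E$. For bounded $k$ the estimate is trivial.
\end{proof}

Since $\ell_1$ embeds isometrically in $\ell_\infty$, Theorems~\ref{th:main}, \ref{th:finite} and~\ref{th:lower} combine into the following statement.

\begin{corollary}
Let $1\le p<2$, $p/2<\alpha<1$, $n\ge2$ and $k\ge16$. Then
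\[
e(\ell_p,\ell_2^n)\asymp n^{\frac1p-\frac12},\qquad e^\alpha(\ell_p,\ell_2^n)\asymp_{\alpha,p}\frac{n^{\frac\alpha p-\frac12}}{\log n},\qquad e_k(\ell_p,\ell_2)\asymp_p\Bigl(\frac{\log k}{\log\log k}\Bigr)^{\frac1p-\frac12}.
\]
The estimates for $p=1$ also hold with $\ell_\infty$ in place of $\ell_1$.
\end{corollary}

\end{document}
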